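# Latent vertex effects can be treated as observed: oracle equivalence and uniform convergence rates for dyadic data

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper asks how much is lost because the vertex effects behind dyadic data are unobserved. For smooth, identified nonparametric models with effects on a torus, the answer is asymptotically nothing. We construct imputed effects whose joint law with the data approaches, in total variation, that of the true effects written in other smooth coordinates. With $p$-dimensional edges and $d$-dimensional effects, this is possible above Hölder smoothness $2+d+p/2$, and this threshold cannot be lowered. Consequently, the conditional edge density can be estimated, up to coordinates, at the minimax uniform rate for $\binom n2$ independent observations. We also obtain Wilks' theorems for structural parameters and for the edge density when missingness depends on the latent effects.

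## 1. Introduction

Let an undirected network have vertices $1,\dots,n$ and edge variables $X=(X_{ij})_{i<j}$. The Aldous–Hoover representation motivates the model
$$U_1,\dots,U_n\overset{i.i.d.}{\sim}\mu,\qquad X_{ij}\mid U\overset{ind.}{\sim}f(\cdot\mid U_i,U_j),\tag{1.1}$$
where $f$ and $\mu$ are unknown and $U=(U_1,\dots,U_n)$ is latent. The latent effects make edges dependent, confound regressions, and influence which edges are observed. An oracle who saw $U$ would face only an i.i.d. sample and a regression with independent errors.

This paper makes three contributions. First, under smoothness and identification conditions, it reduces the dyadic problem to the oracle's problem. The reduction holds in total variation, so it applies to all oracle procedures at once, with no correction for generated regressors or incidental parameters. Second, it determines the smoothness at which such an imputation becomes possible. Third, it derives optimal uniform rates and empirical likelihood inference for complete and incomplete data.

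Kernel estimation of the marginal density of $X_{12}$ was introduced by Graham, Niu and Powell (2024). Chiang and Tan (2023), our starting point, prove uniform rates and, building on Matsushita and Otsu (2021), a Wilks' theorem that is robust to degeneracy. They allow edges to be missing completely at random and leave other mechanisms open. Cattaneo, Feng and Underwood (2024) give minimax rates and confidence bands. Those papers average over the vertex effects, whereas our object is the whole model (1.1).

The closest precedent is Bickel, Choi, Chang and Zhang (2013). They show that in a stochastic blockmodel the likelihood ratios with and without the labels agree asymptotically, up to relabeling. In that setting the labels can be recovered exactly, while continuous effects can be located only to order $n^{-1/2}$. Accordingly, Gao, Lu and Zhou (2015) find that smoothness beyond one derivative does not improve the minimax rate $\sqrt{\log n/n}$ for edge probabilities. We show that for the function $f$, taken up to coordinates, this barrier disappears.

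Nonparametric two-way heterogeneity is also studied in econometrics; see Freeman and Weidner (2023) and Zeleneev (2026). Freeman and Kristensen (2026a) obtain parametric-rate inference for the slope of a linear panel model by removing its incidental parameter bias. Freeman and Kristensen (2026b) establish identification and first-step consistency in nonlinear models. We know of no earlier oracle result for a whole experiment with continuous effects and a nonparametric $f$.

Several ingredients are borrowed. Posterior draws of latent variables go back to Rubin (1987) and Mislevy (1991). Alternating them with estimation is the stochastic EM algorithm of Celeux and Diebolt (1985), and Kauermann and Sischka (2019) use an EM scheme for smooth graphons. Arellano and Bonhomme (2009) show that suitable integration over effects removes first-order incidental parameter bias. Our main step is to choose coordinates in which the estimation error is nearly orthogonal to the vertex scores. A logarithmic Sobolev inequality then compares two posteriors of dimension $nd$.

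### 1.1. Notation and Organization

We write $|\cdot|$ for Euclidean norms, distances on tori and cardinalities, and $\|\cdot\|_2$, $\|\cdot\|_\infty$, $\|\cdot\|_{C^s}$ for the $L^2$, supremum and Hölder norms. For integer $s$, the last requires Lipschitz derivatives of order $s-1$. The symbols $\partial_1,\partial_2$ denote gradients in the two latent arguments. Constants $c,C$, and those implicit in $\lesssim$, depend neither on $n$ nor on the parameter within its class. Throughout, $n$ is sufficiently large.

Section 2 describes the model and the procedure. Section 3 states the results, and Section 4 concludes. The appendices contain all proofs.

## 2. Model and estimator

The effects lie in the torus $\mathbb T=(\mathbb R/\mathbb Z)^d$. The edge space $\mathcal X$ is a finite disjoint union of unit cubes, the largest of dimension $p\ge0$. Its reference measure $\nu$ is Lebesgue measure on each cube, with unit mass at isolated points. This covers binary links, bounded weights, edge covariates and a symbol for a missing edge. Put $D=p+2d$.

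For a smoothness index $\alpha>2$, define three classes:

- $\mathcal F(K)$ consists of conditional densities $\psi(x|u,v)$, symmetric in $(u,v)$, with $\psi\ge1/K$ and $\|\psi\|_{C^\alpha}\le K$.
- $\mathcal M(K)$ consists of densities $\mu\ge 1/K$ on $\mathbb T$ with $\|\mu\|_{C^{\alpha-1}}\le K$.
- $\mathcal D(K)$ consists of diffeomorphisms $\Phi$ of $\mathbb T$ such that the Jacobians of $\Phi$ and $\Phi^{-1}$ have $C^{\alpha-1}$ norm at most $K$.

Write $(f\circ\Phi)(x|u,v)=f(x|\Phi(u),\Phi(v))$ and $\Phi(U)=(\Phi(U_i))_{i\le n}$. The parameters
$$\theta=(f,\mu)\quad\text{and}\quad\theta^\Phi=(f\circ\Phi,\mu^\Phi),\qquad \mu^\Phi=(\mu\circ\Phi)|\det\nabla\Phi|,$$
give $X$ the same law. Coordinates on $\mathbb T$ can therefore never be learned.

**Definition 1** (Identified effects). A conditional density $f$ is *$M$-identified* if every Borel map $\varphi:\mathbb T\to\mathbb T$ satisfies
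$$\|f\circ\varphi-f\|_2\ge M^{-1}\|\varphi-\mathrm{id}\|_2.\tag{2.1}$$

For $u\in\mathbb T^n$ let $L_\psi(u)=\sum_{i<j}\log\psi(X_{ij}|u_i,u_j)$. Cut $\mathbb T$ into cubes of side $\varrho=1/\lfloor(n/\log^2n)^{1/d}\rfloor$. Call $u$ *regular* if each cube contains between $n\varrho^d/(2M)$ and $2Mn\varrho^d$ of its points. The procedure uses three operations.

*Starting.* Maximize $L_\psi(u)$, to within one, over $M$-identified $\psi\in\mathcal F(M)$ and regular $u$. Pair the resulting $\psi$ with the uniform density.

*Imputing.* Given $\hat\theta=(\hat f,\hat\mu)$, make one draw $\hat U$ from
$$\rho_{\hat\theta}(du\mid X)\propto e^{L_{\hat f}(u)}\prod_i\hat\mu(u_i)\,du .$$

*Smoothing.* Take positions $V\in\mathbb T^n$, a radius $K$, and a bandwidth $\lambda$ with $1/\lambda\in\mathbb N$. Cut $\mathcal X\times\mathbb T^2$ into cells $Q=J\times Q_1\times Q_2$ of side $\lambda$, and let $I_Q=\{(i,j):i\ne j,\ V_i\in Q_1,\ V_j\in Q_2\}$. Choose $\hat f\in\mathcal F(K)$ to minimize
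$$\max_Q\frac1{|I_Q|\nu(J)}\Big|\sum_{(i,j)\in I_Q}\Big\{1(X_{ij}\in J)-\int_J\hat f(x|V_i,V_j)\,d\nu\Big\}\Big|,\tag{2.2}$$
with $0/0=0$. Choose $\hat\mu\in\mathcal M(K)$ to minimize the largest discrepancy between its probabilities and the frequencies of $V$ over the cubes of the grid of side $1/\lceil\log n\rceil$.

The *pilot estimator* splits $\lfloor n/\log n\rfloor$ vertices into a fixed number of equal groups. It starts on the subarray of the first group. On each further subarray it imputes from the current estimate and then smooths with $V=\hat U$. Section C.1 specifies the tuning. Every estimate is rounded to a finite $n^{-1}$-net in the supremum norm, so that coordinate changes chosen as functions of it are measurable.

## 3. Theoretical results

### 3.1. Oracle equivalence

**Assumption 1** (Model). The data follow (1.1) with $\theta\in\Theta$, where $\Theta$ consists of the pairs in $\mathcal F(M)\times\mathcal M(M)$ whose first component is $M$-identified.

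**Assumption 2** (Smoothness). $\alpha>\alpha^*:=2+D/2$.

Condition (2.1) says that different types behave differently and that $f$ has no symmetry. Up to the constant, it is stable under small $C^1$ perturbations.

For an example with $d=1$, let $e(u)=e_0+(\cos2\pi u,2\sin2\pi u)$, where neither coordinate of $e_0$ vanishes. Take a smooth positive $f=f_*(x)+a(x)\,e(u)\cdot e(v)$ with $\int a\,d\nu=0$ and $a\neq0$. The Procrustes inequality (Tu et al., 2016, Lemma 5.4) gives $\|f\circ\varphi-f\|_2\gtrsim\|e\circ\varphi-Oe\|_2$ for some orthogonal $O$. The right side is $\gtrsim|O-I|$, since no nontrivial orthogonal map or infinitesimal rotation preserves this ellipse. Thus (2.1) holds. If $\int e\mu=0$, the law of $X_{12}$ given $U_1$ does not depend on $U_1$. Hence $\Theta$ includes arrays that are degenerate at every design point.

**Theorem 1** (Oracle equivalence). *Under Assumptions 1 and 2, there is a constant $C$ for which the following hold.*

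*(i) Compute the pilot from a subarray of $X$, and impute $\hat U$ on all of $X$. For each $\theta$, one can couple $(X,\hat U)$ with a vector $U$ and a random $\Phi\in\mathcal D(C)$ so that $(X,U)$ follows (1.1) and*
$$\inf_{\theta\in\Theta}P_\theta\big(\hat U_i=\Phi(U_i)\text{ for all }i\le n\big)\to1 .$$

*(ii) Compute the pilot $(\hat f,\hat\mu)$ instead from the array $X^0$ on $\lfloor n/\log n\rfloor$ additional vertices. There is $\Phi\in\mathcal D(C)$, depending only on $(\theta,X^0)$, such that $\|\hat f\circ\Phi-f\|_\infty=o_P(n^{-1/2})$ and*
$$\sup_{\theta\in\Theta}\big\|\mathrm{Law}_\theta(X^0,X,\hat U)-\mathrm{Law}_\theta(X^0,X,\Phi(U))\big\|_{TV}\to0 .$$

Section C.1 proves this theorem and the following corollary.

**Corollary 1** (Comparison of experiments). *Let Assumptions 1 and 2 hold.*

*(i) For $d=1$, the Le Cam distance between observing $X$ and observing $X$ together with the circular order of the $U_i$, up to reversal, tends to zero.*

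*(ii) Take $\Theta_0\subset\Theta$ and any losses in $[0,1]$ that are invariant under $\theta\mapsto\theta^\Phi$. Let $R_n$ be the minimax risk over $\Theta_0$ based on $X$. Let $R_n^\circ$ be the minimax risk over $\{\theta^\Phi:\theta\in\Theta_0,\Phi\in\mathcal D(C)\}$ based on $(X,U)$. With $n'=n+\lfloor n/\log n\rfloor$,*
$$R^\circ_{n'}\le R_{n'}\le R_n^\circ+o(1),$$
*uniformly over $\Theta_0$ and the losses.*

**Remark 1** (Interpretation). Theorem 1 concerns laws. The draw $\hat U$ does not recover the realized effects. Rather, it is a smooth image of another vector that could equally well have generated $X$. This suffices for inference on any feature of $\theta$ that does not depend on coordinates.

For the lower bounds, $\Theta$ must have an interior point. The example above supplies one when $d=1$ and $M$ is large.

**Assumption 3** (Interior point). Some infinitely differentiable $f_0\in\mathcal F(M/2)$ is $(M/2)$-identified, and $M\ge2$.

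**Theorem 2** (Sharpness of the threshold). *Let Assumption 3 hold and $\max(d,2+d/2)<\alpha<\alpha^*$. Let $\hat U$ be any randomized function of $X$ and of an array $X^0$ on at most $n$ additional vertices. Fix any $K$. For each $\theta$, take any coupling with $(U,\Phi)$ in which $(X^0,X,U)$ follows the model and $\Phi\in\mathcal D(K)$. Then*
$$\inf_{\theta\in\Theta}P_\theta\big(\hat U=\Phi(U)\big)\to0.$$

The proof is in Section C.2. For scalar effects, the threshold is $3$ with binary edges and $7/2$ with real-valued edges.

### 3.2. Uniform convergence rates

Let $\mathrm{dist}(\psi,f)=\inf_\Phi\|\psi\circ\Phi-f\|_\infty$, where $\Phi$ ranges over the homeomorphisms of $\mathbb T$.

**Theorem 3** (Uniform convergence rates for the conditional density). *Let $\epsilon_n=(\log n/n^2)^{\alpha/(2\alpha+D)}$. Under Assumptions 1 and 2, some estimator based on $X$ satisfies*
$$\sup_{\theta\in\Theta} P_\theta\big(\mathrm{dist}(\tilde f,f)>C\epsilon_n\big)\to0.$$
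*If Assumption 3 also holds, every estimator satisfies $\sup_\Theta P_\theta(\mathrm{dist}(\tilde f,f)>c\epsilon_n)\ge1/2$.*

Section C.3 gives the proof. This is the rate for $\binom n2$ independent observations with known regressors, and it is faster than $n^{-1/2}$.

### 3.3. Inference for complete dyadic data

From now on $\theta$ is fixed, and $\hat f,\hat U$ are as in Theorem 1(ii). Write $\hat f_{ij}=\hat f(\cdot|\hat U_i,\hat U_j)$. For vectors $(y_a)$, let $\ell\{y_a\}=2\sup_t\sum_a\log(1+t\cdot y_a)$ be the empirical likelihood statistic for a zero mean. Consider a parameter $\beta$ and a moment function $S(x,\beta,g)\in\mathbb R^k$, whose nuisance argument $g$ is a density on $\mathcal X$.

**Assumption 4** (Orthogonal moments). At the true $\beta$, whenever $\delta=\|g-f(\cdot|u,v)\|_\infty\le c$,
$$|S(x,\beta,g)|\le C,\qquad |S(x,\beta,g)-S(x,\beta,f(\cdot|u,v))|\le C\delta,$$
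$$\Big|\int S(x,\beta,g)f(x|u,v)\,d\nu\Big|\le C\delta^2 .$$
The variance $\Sigma$ of $S(X_{12},\beta,f(\cdot|U_1,U_2))$ is nonsingular.

This is the usual Neyman orthogonality for a model with observed $U$.

**Theorem 4** (Wilks' theorem with complete data). *Under Assumptions 1, 2 and 4,*
$$\ell\{S(X_{ij},\beta,\hat f_{ij})\}_{i<j}\overset d\to\chi^2_k .$$

Thus the dyads may be treated as $\binom n2$ independent observations. See Section C.4 for the proof.

**Remark 2** (Logit with nonparametric heterogeneity). Let $X_{ij}=(Y_{ij},W_{ij})$, where the binary $Y_{ij}$ has conditional log-odds $\beta\cdot W_{ij}+a(U_i,U_j)$ and $a$ is unknown. Put $e^{a_g}=E_g[Ye^{-\beta\cdot W}]/P_g(Y=0)$ and use the score of Tan (2019),
$$S=\{W-E_g[W|Y=0]\}\{Ye^{-\beta\cdot W-a_g}-(1-Y)\}.$$
Given the effects, its mean is $(e^{a-a_g}-1)P(Y=0)\{E[W|Y=0]-E_g[W|Y=0]\}$. This is a product of two errors, as Assumption 4 requires.

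### 3.4. Inference for incomplete dyadic data

Let $\mathcal X=[0,1]\cup\{*\}$, with $X_{ij}=Y_{ij}$ if $Z_{ij}=1$ and $X_{ij}=*$ otherwise. The target is the density $\vartheta$ of $Y_{12}$ at a point $x\in(0,1)$.

**Assumption 5** (Selection on latent effects). (i) $Z_{ij}$ and $Y_{ij}$ are independent given $(U_i,U_j)$. (ii) The kernel $\mathsf K$ is a bounded symmetric density with compact support, $nh/\log n\to\infty$, and $n^2h^5\to0$.

The probability of observing an edge is thus an unknown function of unobserved variables. Put $\mathsf K_h(y)=h^{-1}\mathsf K((x-y)/h)$, $\hat\pi_{ij}=1-\hat f_{ij}(*)$ and $\hat m_{ij}=\hat\pi_{ij}^{-1}\int_0^1\mathsf K_h\hat f_{ij}$. Following Robins, Rotnitzky and Zhao (1994), define
$$A_{ij}=\hat m_{ij}+Z_{ij}\{\mathsf K_h(Y_{ij})-\hat m_{ij}\}/\hat\pi_{ij}.$$
Let $\hat\vartheta$ be the average of the $A_{ij}$, and $\hat\vartheta^{(i)}$ the average without vertex $i$. The jackknife pseudo-values, their variance, and its correction in the manner of Efron and Stein (1981) are
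$$V_i=n\hat\vartheta-(n-1)\hat\vartheta^{(i)},\quad \Gamma^2=\frac1n\sum_i(V_i-\hat\vartheta)^2,\quad\Gamma_m^2=\Gamma^2-\frac2n\binom n2^{-1}\sum_{i<j}(A_{ij}-\hat\vartheta)^2 .$$

**Theorem 5** (Wilks' theorem with incomplete data). *Under Assumptions 1, 2 and 5, whether or not the array is degenerate at $x$,*
$$(\Gamma^2/\Gamma_m^2)\,\ell\{V_i-\vartheta\}_{i\le n}\overset d\to\chi_1^2 .$$

Section C.5 contains the proof.

## 4. Conclusion

In smooth identified dyadic models, one imputation supplies data that can be analyzed as if the vertex effects were observed. The critical smoothness for this is $2+d+p/2$.

The results do not cover latent spaces with boundary, models with symmetries such as pure distance models, or effects that weaken with $n$. The tuning uses $\alpha,d,M$, and we make no claim of computational efficiency. The case $\alpha=\alpha^*$ is open. Theorem 2 also leaves open whether randomizations that alter $X$ can give Le Cam equivalence below $\alpha^*$.

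## Appendix A. Some standard results

**(F1) Hölder calculus** (Hörmander, 1976, Appendix A). For $0<s<t$,
$$\|g\|_{C^s}\lesssim\|g\|_\infty^{1-s/t}\|g\|_{C^t}^{s/t},\qquad\|gh\|_{C^s}\lesssim\|g\|_{C^s}\|h\|_\infty+\|g\|_\infty\|h\|_{C^s}.$$
If $N$ is smooth near a fixed compact set containing the range of $g$, then $\|N\circ g\|_{C^s}\lesssim1+\|g\|_{C^s}$. For $\Phi\in\mathcal D(K)$ and $s\le\alpha$, $\|g\circ\Phi\|_{C^s}\lesssim\|g\|_{C^s}$. Inverse and implicit functions inherit $C^\alpha$ bounds when the relevant inverse Jacobians are bounded. On a torus, smoothing at scale $\lambda$ gives $g_\lambda$ with $\|g_\lambda-g\|_\infty\lesssim\lambda^s\|g\|_{C^s}$ and $\|g_\lambda\|_{C^{s+1}}\lesssim\lambda^{-1}\|g\|_{C^s}$.

**(F2) Entropy** (van der Vaart and Wellner, 1996, Theorem 2.7.1). A $C^s$ ball on a $k$-dimensional cube or torus has a supremum-norm $\epsilon$-net of log-cardinality $O(\epsilon^{-k/s})$.

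**(F3) Logarithmic Sobolev inequality** (Bakry and Émery, 1985; Bobkov and Ledoux, 2000). If $P\propto e^{-W}$ on a convex domain and $\nabla^2W\succeq aI$, then
$$KL(Q\|P)\le(2a)^{-1}E_Q|\nabla\log(dQ/dP)|^2.$$

**(F4) Change of measure.** Data processing gives $Q(A)\le\{KL(Q\|P)+\log2\}/\log\{1/P(A)\}$. Pinsker's inequality gives $2\|Q-P\|_{TV}^2\le KL(Q\|P)$.

**(F5) Empirical likelihood** (Owen, 1990, proof of Theorem 1). Let $y_1,\dots,y_N$ have average $\bar y=O_P(N^{-1/2})$ and $\max|y_a|=o_P(N^{1/2})$. If $\hat\Sigma=N^{-1}\sum y_ay_a^\top$ and its inverse are $O_P(1)$, then $\ell\{y_a\}=N\bar y^\top\hat\Sigma^{-1}\bar y+o_P(1)$.

## Appendix B. Auxiliary lemmas

Assumption 1 and $\alpha>2$ are in force throughout. By Chernoff's bound, $U$ is regular with probability $1-O(1/n)$. Set $X_{ji}=X_{ij}$, let $\|\cdot\|$ be the norm of $L^2(\nu)$, and write $\xi_{ij}[g]=g(X_{ij})-E[g(X_{ij})|U]$. Sums over $j$ omit $j=i$ unless stated otherwise.

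**Lemma 1.** *Let $U$ be regular, and let $\zeta$ be either $\mu$ or the empirical measure of $U$.*

*(i) For $u,u'\in\mathbb T$, $\int\|f(\cdot|u,v)-f(\cdot|u',v)\|^2dv\gtrsim|u-u'|^2$.*

*(ii) For $u\in\mathbb T^n$, $\sum_{i\ne j}\|f(\cdot|u_i,u_j)-f(\cdot|U_i,U_j)\|^2\gtrsim n|u-U|^2$.*

*(iii) For $a\in L^2(\zeta;\mathbb R^d)$, $u\in\mathbb T$ and $w\in\mathbb R^d$,*
$$\iint\|\partial_1f\cdot a(u)+\partial_2f\cdot a(v)\|^2d\zeta\, d\zeta\gtrsim\int|a|^2d\zeta,\qquad\int\|\partial_1f(\cdot|u,v)\cdot w\|^2d\zeta(v)\gtrsim|w|^2.$$

*Proof.* For (i), apply (2.1) to the map that translates a small ball around $u$ by $u'-u$ and fixes all other points. Square, divide by the volume, and shrink the ball.

For (ii), divide each cube of side $\varrho$ equally among the $U_i$ it contains. This gives sets $T_i$ of volume $\asymp1/n$. Let $w_i=u_i-U_i$ and $\varphi(z)=z+w_i$ on $T_i$. On $T_i\times T_j$, the bound on second derivatives gives
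$$f\circ\varphi-f=f(\cdot|u_i,u_j)-f(\cdot|U_i,U_j)+O(\varrho|w_i|+\varrho|w_j|).$$
If $S$ denotes the sum in (ii), then (2.1) yields $|w|^2/n\lesssim S/n^2+(\varrho^2+n^{-1})|w|^2/n$. The last term can be absorbed on the left.

For the first bound in (iii), take $\varphi=\mathrm{id}+ta$ in (2.1), or $u=U+ta(U)$ in (ii), and let $t\to0$. The second bound holds for Lebesgue measure by (i). It passes to $\zeta$ because the integrand is Lipschitz in $v$ and each cube has mass $\asymp\varrho^d$. ∎

**Lemma 2.** *Condition on $U$. Let $F_{ij}(x,u)$, for $u$ in a subset of $\mathbb T^n$, be bounded by $B$ and $n^2B$-Lipschitz in $u$. With probability at least $1-e^{-3n}$, for all such $u$, the matrix $(\xi_{ij}[F_{ij}(\cdot,u)])_{i\ne j}$ has operator norm $O(B\sqrt{n\log n})$. Its vector of row sums then has norm $O(Bn\sqrt{\log n})$.*

*Proof.* For fixed $u$ and fixed unit vectors, Hoeffding's inequality bounds the tail of the bilinear form by $2e^{-ct^2/B^2}$. Take a union bound over $1/4$-nets of the unit sphere and an $n^{-3}$-net for $u$. Together these have $e^{O(n\log n)}$ elements. ∎

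**Lemma 3.** *Let $\delta,\delta_1\to0$ and $0\le t\le n$. Consider at most $e^t$ pairs $\theta'=(\psi,\mu')\in\mathcal F(K)\times\mathcal M(K)$, possibly depending on $U$, with $\|\psi-f\|_\infty\le\delta$ and $\|\psi-f\|_{C^1}\le\delta_1$. Put*
$$r_0=\delta+\delta_1\sqrt{t/n}+\sqrt{\log n/n}.$$
*With probability $1-O(1/n)$, all these pairs satisfy $\rho_{\theta'}(\max_i|u_i-U_i|>Cr_0\mid X)\le1/n$.*

*Proof.* Condition on a regular $U$. Products of Hellinger affinities and Lemma 1(ii) give the first bound below. Products of $\chi^2$ integrals give the second:
$$Ee^{\{L_\psi(u)-L_f(U)\}/2}\le e^{-cn|u-U|^2+Cn^2\delta^2},\qquad Ee^{L_f(U)-L_\psi(U)}\le e^{Cn^2\delta^2}.$$
Apply Markov's inequality, with a union bound over the pairs and an $n^{-3}$-net for $u$. With probability $1-O(e^{-n})$,
$$L_\psi(u)-L_\psi(U)\le-cn|u-U|^2+Cn^2r_0^2\quad\text{for all }u.$$
Integration over $\max_i|u_i-U_i|\le n^{-2}$ shows that the normalizing constant of $\rho_{\theta'}$ is at least $e^{L_\psi(U)-Cn\log n}$. Hence $|u-U|^2\le C_1nr_0^2$ outside a set of posterior mass $e^{-n}$.

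Now fix $i$ and $(u_j)_{j\ne i}$ with $\sum_j|u_j-U_j|^2\le C_1nr_0^2$. Let $L_i(z)=\sum_j\log\psi(X_{ij}|z,u_j)$ and $s=|z-U_i|$. Replacing each $u_j$ by $U_j$ changes $L_i(z)-L_i(U_i)$ by $O(s\sum_j|u_j-U_j|)=O(nr_0s)$.

After this replacement, the centered part is also $O(nr_0s)$. Indeed, apply Hoeffding's inequality on a grid in $z$, separately to $\log f$ and to $\log(\psi/f)$. With probability $1-O(1/n)$, for all the pairs,
$$\max_i\sup_z\Big|\sum_j\xi_{ij}[\partial_1\log\psi(\cdot|z,U_j)]\Big|\lesssim\sqrt{n\log n}+\delta_1\sqrt{n(t+\log n)}\lesssim nr_0 .$$
The mean part equals $-\sum_jKL(\psi(\cdot|U_i,U_j)\|\psi(\cdot|z,U_j))+O(n\delta s)$. Lemma 1(ii), with only coordinate $i$ moved, bounds the sum of divergences below by $(c-C\delta_1^2)ns^2$. Therefore
$$L_i(z)-L_i(U_i)\le-cns^2+Cnr_0s.$$
Also $\int e^{L_i}\mu'\gtrsim n^{-d}e^{L_i(U_i)}$. For large $C_2$, the conditional posterior probability of $|u_i-U_i|>C_2r_0$ is thus at most $n^{-3}$. Sum over $i$. ∎

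Call $(\hat f,\hat\mu)\in\mathcal F(K)\times\mathcal M(K)$ *$(\lambda,\omega)$-accurate* if some $\varphi\in\mathcal D(K)$ satisfies
$$\|\hat f\circ\varphi-f\|_\infty\le K\lambda^\alpha,\qquad\|\hat\mu^\varphi-\mu\|_\infty\le K\omega .$$
Here $\omega\le1$ and $n^{-1/\alpha}\le\lambda\to0$. Constants below may depend on $K$.

**Lemma 4.** *Let $\hat\theta$ be $(\lambda,\omega)$-accurate and $\zeta$ be as in Lemma 1. There is $\Phi\in\mathcal D(C)$, depending only on $(\theta,\hat\theta,\zeta)$, such that $(\psi,\mu')=\hat\theta^\Phi$ satisfies*
$$\|\psi-f\|_\infty\lesssim\lambda^\alpha,\qquad\|\psi-f\|_{C^1}\lesssim\lambda^{\alpha-1},\qquad\|\mu'-\mu\|_\infty\lesssim\omega+\lambda.$$
*Moreover, $\kappa(u,v)=\int f\,\partial_1\log(\psi/f)\,d\nu$ satisfies*
$$|\kappa|\lesssim\lambda^\alpha,\qquad|\nabla\kappa|\lesssim\lambda^{\alpha-1},\qquad\sup_u\Big|\int\kappa(u,v)\,d\zeta(v)\Big|\lesssim\lambda^{2\alpha-1}.\tag{B.1}$$

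*Proof.* Let $\Delta=\hat f\circ\varphi-f$. Smooth $\partial_1\log f$ in $(u,v)$ at scale $\lambda$ to obtain $s(x|u,v)$. The error is $O(\lambda^{\alpha-1})$, and $\|s(x|\cdot,\cdot)\|_{C^\alpha}\lesssim1/\lambda$. Define
$$b(u)=\iint\Delta\,s\,d\nu\,d\zeta(v),\qquad I(u)=\iint ss^\top f\,d\nu\,d\zeta(v),$$
$$(Ta)(u)=\iint s(x|u,v)\,\{s(x|v,u)\cdot a(v)\}\,f\,d\nu\,d\zeta(v).$$
The operator $I+T$ is self-adjoint on $L^2(\zeta;\mathbb R^d)$, with quadratic form
$$\frac12\iiint\{s(x|u,v)\cdot a(u)+s(x|v,u)\cdot a(v)\}^2f\,d\nu\,d\zeta\,d\zeta.$$
By Lemma 1(iii), this form is coercive and the matrices $I(u)$ are uniformly positive definite.

Solve $(I+T)a=-b$, and define $a$ on all of $\mathbb T$ by $a=-I^{-1}(b+Ta)$. Since $\|b\|_\infty\lesssim\lambda^\alpha$, the norm of $a$ is $O(\lambda^\alpha)$, first in $L^2(\zeta)$ and then uniformly. By (F1),
$$\|b\|_{C^\alpha}\lesssim1,\qquad\|Ta\|_{C^\alpha}\lesssim\lambda^{\alpha-1},\qquad\|I^{-1}\|_{C^\alpha}\lesssim1/\lambda.$$
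The product inequality gives $\|a\|_{C^\alpha}\lesssim1$, and interpolation gives $\|\nabla a\|_\infty\lesssim\lambda^{\alpha-1}$. Hence $\Phi=\varphi\circ(\mathrm{id}+a)$ belongs to $\mathcal D(C)$ and satisfies the first three bounds.

Since $f$ and $\psi$ integrate to one, $\kappa=-\int(\psi-f)\,\partial_1\log\psi\,d\nu$. This gives the first two bounds in (B.1). Finally,
$$\psi-f=\Delta+\partial_1f\cdot a(u)+\partial_2f\cdot a(v)+O(\lambda^{2\alpha-1}),\qquad\partial_1\log\psi=s+O(\lambda^{\alpha-1}).$$
So $\int\kappa\,d\zeta=-b-(I+T)a+O(\lambda^{2\alpha-1})=O(\lambda^{2\alpha-1})$. ∎

**Lemma 5.** *Let $\alpha>3$. Consider either one nonrandom $(\lambda,\omega)$-accurate pair with $\zeta=\mu$, or at most $e^n$ such pairs with $\zeta$ the empirical measure. For each pair, take $\Phi$ from Lemma 4. Put $\rho=\rho_\theta(\cdot|X)$, $\rho'=\rho_{\hat\theta^\Phi}(\cdot|X)$ and*
$$r=C(\lambda^{\alpha-1}+\sqrt{\log n/n}),\qquad B=\{u:\max_i|u_i-U_i|\le r\}.$$
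*With probability $1-O(1/n)$, for all the pairs, both measures give $B$ mass at least $1-1/n$, and their normalized restrictions satisfy*
$$KL(\rho'_B\|\rho_B)\lesssim\sigma^2:=n^2r^2\lambda^{2\alpha-2}+\omega+\lambda.$$

Note that $\rho'$ is the conditional law of $\Phi^{-1}(\hat U)$ when $\hat U$ is imputed from $\hat\theta$.

*Proof.* The mass bounds follow from Lemma 3. Identify $B$ with a convex subset of $\mathbb R^{nd}$.

We first bound the curvature of $\log\rho$. Lemma 1(ii), applied infinitesimally, gives
$$-E[w^\top\nabla^2L_f(U)w\mid U]=\sum_{i<j}\int\frac{(\partial_1f\cdot w_i+\partial_2f\cdot w_j)^2}{f}\,d\nu\gtrsim n|w|^2 .$$
The centered Hessian has norm $O(\sqrt{n\log n})$, by Lemma 2 for the off-diagonal blocks and Hoeffding's inequality for the diagonal blocks. Since $\alpha>3$, moving within $B$ changes the Hessian by $O(nr)$, and the factors $\mu(u_i)$ contribute $O(1)$. Thus $-\nabla^2\log\rho\succeq cnI$ on $B$.

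Next let $G=\partial_1\log(\psi/f)$. The $i$th block of $\nabla\log(\rho'/\rho)$ is
$$\sum_j\xi_{ij}[G(\cdot|u_i,u_j)]+\sum_j\int G(x|u_i,u_j)f(x|U_i,U_j)\,d\nu+\nabla\log(\mu'/\mu)(u_i).$$
Since $|G|\lesssim\lambda^{\alpha-1}$, Lemma 2 and a union bound show that the first terms form a vector of norm $O(\lambda^{\alpha-1}n\sqrt{\log n})$.

On $B$, the second term equals $\sum_j\kappa(U_i,U_j)+O(nr\lambda^{\alpha-1})$. By (B.1), this sum is $O(n\lambda^{2\alpha-1}+\lambda^\alpha\sqrt{n\log n})$. This is immediate for the empirical measure and follows from Hoeffding's inequality when $\zeta=\mu$. So each second term is $O(nr\lambda^{\alpha-1})$.

Interpolation with the $C^2$ bound shows that the third term is $O(\sqrt{\omega+\lambda})$. Altogether $\sup_B|\nabla\log(\rho'/\rho)|^2\lesssim n\sigma^2$. Apply (F3). ∎

**Lemma 6.** *Under Assumption 2, there is $a_0>0$ such that the starting value is $(n^{-a_0},1)$-accurate with probability $1-O(1/n)$.*

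*Proof.* By (F2), $\mathcal F(M)$ has an $n^{-1/2}$-net with $e^{O(n)}$ elements. Hoeffding's inequality and a net for $u$ give
$$\sup_{\psi,u}|L_\psi(u)-E[L_\psi(u)|U]|\lesssim n^{3/2}\sqrt{\log n}.$$
When $U$ is regular, $(f,U)$ is feasible. The maximizer $(\hat f,\tilde u)$ therefore satisfies
$$\sum_{i\neq j}\|\hat f(\cdot|\tilde u_i,\tilde u_j)-f(\cdot|U_i,U_j)\|^2\lesssim n^{3/2}\sqrt{\log n}.$$

Let $\gamma$ be the average over $i$ of the uniform law on the product of the $\varrho$-cubes containing $U_i$ and $\tilde u_i$. Both marginal densities of $\gamma$ are bounded above and below. In the Hilbert space $\mathcal H=L^2(\nu\otimes\gamma)$ of functions of $(x,v,v')$, put
$$F(u)=f(x|u,v),\qquad G(w)=\hat f(x|w,v').$$
These maps from $\mathbb T$ to $\mathcal H$ are bounded in $C^\alpha$ and, by Lemma 1(i), bi-Lipschitz. The preceding bound gives
$$\int\|F(u)-G(w)\|_{\mathcal H}^2\,d\gamma(u,w)\le n^{-c}.\tag{B.2}$$
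The distance from $F(u)$ to $G(\mathbb T)$ is Lipschitz in $u$. It is therefore at most $\eta=n^{-c'}$ for every $u$.

Mollify $\nabla G$ at a small fixed scale to obtain $S$, and set $E_u(w)=\langle G(w)-F(u),S(w)\rangle_{\mathcal H}\in\mathbb R^d$. Take any $w_0$ with $\|G(w_0)-F(u)\|_{\mathcal H}\le\eta$. On a ball of small fixed radius around $w_0$, the Jacobian of $E_u$ is close to the Gram matrix of $\nabla G$, which is uniformly positive definite. As $|E_u(w_0)|\lesssim\eta$, that ball contains exactly one zero $\varphi(u)$, at distance $O(\eta)$ from $w_0$. All choices of $w_0$ lie within $O(\eta)$ of one another, so $\varphi$ is well defined. It is bounded in $C^\alpha$ by (F1).

Now $G\circ\varphi-F$ is uniformly $O(\eta)$ and bounded in $C^2$, so its derivative is $O(\sqrt\eta)$. It follows that $|\varphi(u)-\varphi(u')|\gtrsim|u-u'|$. Thus $\varphi$ is an injective local diffeomorphism. Its image is open and closed, and hence $\varphi\in\mathcal D(C)$.

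By (B.2), $\int|w-\varphi(u)|^2d\gamma$ is polynomially small. Another use of (B.2) shows the same for $\|\hat f\circ\varphi-f\|_2$. The Lipschitz bound converts this into a polynomially small supremum norm. ∎

**Lemma 7.** *Let $(X,V)$ follow (1.1) with parameter $(f_1,\mu_1)\in\mathcal F(K)\times\mathcal M(K)$. Smooth with $\lambda\to0$ and $t=n^2\lambda^{2\alpha+D}\ge C\log n$. Let $A$ be the event that every grid cube of side $\lambda$ contains at least $cn\lambda^d$ of the $V_i$. Then*
$$P(A,\ \|\hat f-f_1\|_\infty>C\lambda^\alpha)\le e^{-c't},\qquad P(\|\hat\mu-\mu_1\|_\infty>C/\log n)\le e^{-c'\sqrt n}.$$

*Proof.* Given $V$ in $A$, Bernstein's inequality and a union bound show that (2.2), evaluated at $f_1$, exceeds $\lambda^\alpha$ with probability at most $e^{-c't}$. Otherwise $\Delta=\hat f-f_1$ has, on every cell, a weighted average of modulus at most $2\lambda^\alpha$. By continuity, $|\Delta|\le2\lambda^\alpha$ somewhere in each closed cell. Interpolation gives $\|\Delta\|_\infty\le2\lambda^\alpha+C\lambda\|\Delta\|_\infty^{1-1/\alpha}$, so $\|\Delta\|_\infty\lesssim\lambda^\alpha$.

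All frequencies used for $\hat\mu$ are within $n^{-1/4}$ of their means, except with probability $e^{-c'\sqrt n}$. The same argument with the Lipschitz bound finishes the proof. ∎

## Appendix C. Proofs of the main results

### C.1. Proof of Theorem 1 and Corollary 1

Let $a^*=1/(\alpha+D/2)$ and $q=2(\alpha-1)a^*$. Assumption 2 is equivalent to $q>1$, and it implies $\alpha>3$. Decreasing $a_0$ if necessary, choose
$$a_0<a_1<\dots<a_k=a_{k+1}<a^*,\qquad a_{j+1}<qa_j,\qquad2(\alpha-1)a_k>1 .$$
Use $k+2$ groups of size $m\asymp n/\log n$, and bandwidths $\lambda_j=1/\lceil m^{a_j}\rceil$. We show by induction that the $j$th estimate is $(\lambda_j,1)$-accurate with probability tending to one. Lemma 6 gives the case $j=0$.

Condition on an accurate $j$th estimate, which is independent of the next subarray. Apply Lemma 5 to that subarray with $\zeta=\mu$. Then
$$\sigma^2\lesssim(m^{2-4(\alpha-1)a_j}+1)\log m .$$
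Put $t=m^2\lambda_{j+1}^{2\alpha+D}$. The inequalities $a_{j+1}<qa_j$ and $a_{j+1}<a^*$ imply that $t/(\sigma^2+\log m)\to\infty$. Choose the next radius large enough to contain $\theta^{\Phi^{-1}}$. It depends only on the preceding constants.

Under the true law of $(X,U)$, the first event in Lemma 7, with $V=\Phi(U)$, has probability at most $e^{-c't}$. By Markov's inequality, its $\rho(\cdot|X)$-probability is at most $e^{-c't/2}$ with probability tending to one. Lemma 5 and (F4) then bound its probability for $V=\hat U$ by $o(1)+C(\sigma^2+1)/t=o(1)$.

The event $A$ holds for $\hat U$ with probability tending to one. Indeed, $U$ is regular, $\Phi^{-1}(\hat U)\in B$, and $r+\varrho=o(\lambda_{j+1})$. The last relation uses $q<\alpha-1$ and $a^*<\min(1/2,1/d)$. This completes the induction.

In the last round $\sigma^2=O(1)$, so the second bound in Lemma 7 transfers in the same way. The pilot is therefore $(\lambda_k,1/\log n)$-accurate with probability tending to one, uniformly over $\Theta$.

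For (ii), condition on $X^0$, and take $\Phi$ from Lemma 4 with $\zeta=\mu$. The randomization used by the pilot is regarded as part of $X^0$. Set $\Phi=\mathrm{id}$ when the pilot is not accurate. Since $n\lambda_k^{2\alpha-2}\le n^{-c}$, Lemma 5 applied to $X$ has $\sigma^2\to0$. Pinsker's inequality gives $E\|\rho'-\rho\|_{TV}\to0$, which is the asserted convergence. Also $\lambda_k^\alpha=o(n^{-1/2})$.

For (i), round the pilot further, to a $\lambda_k^\alpha$-net for $\hat f$ and a $(1/\log n)$-net for $\hat\mu$. This preserves accuracy. By (F2) and $Da^*<1$, there are $e^{o(n)}$ possible values. Apply Lemma 5, with the empirical measure, to all the accurate ones at once. Again $E\|\rho'-\rho\|_{TV}\to0$.

Now, given $(X,\hat\theta,\Phi)$, draw a new vector $U$ from $\rho$, maximally coupled with $\Phi^{-1}(\hat U)\sim\rho'$. Its law given $X$ is the true posterior, so $(X,U)$ follows (1.1). This proves (i).

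Corollary 1(i) follows because diffeomorphisms of the circle preserve circular order up to reversal. In (ii), the first inequality holds because the oracle may ignore $U$. For the second, apply an oracle rule to $(X,\hat U)$. Given $X^0$, the pair $(X,\Phi(U))$ follows the model with parameter $\theta^{\Phi^{-1}}$, so Theorem 1(ii) gives the bound. ∎

### C.2. Proof of Theorem 2

Fix $\tau>d/2$ and $\alpha'$ with $\max(d,2+\tau)<\alpha'<\alpha$. For $\gamma\in(\alpha,\alpha^*)$ put
$$\lambda=1/\lceil n^{1/(\gamma+D/2)}\rceil,\qquad\eta=\frac12-\frac{\gamma-1}{\gamma+D/2}>0,$$
so that $\sqrt n\lambda^{\gamma-1}\asymp n^\eta$. As $\gamma\uparrow\alpha^*$ we have $\eta\downarrow0$. We may thus fix $\gamma>D/2$ with $\lambda^{-D}\lesssim n^{1-2\eta}$ and $(1-\eta)(1-1/\alpha')>1/2$. Set $\varpi=(\log n)^{-2}$ and $\sigma^2=n\varpi\lambda^{2\gamma-2}$. Note that $\sigma$ grows polynomially.

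*Step 1: a prior and two copies.* Define the slabs $T_1=\{0\le u_1\le1/4\}$ and $T_2=\{1/2\le u_1\le1/2+\varpi\}$ in $\mathbb T$. A *bump* is a product of three factors in $x,u,v$, plus its mirror image in $(u,v)$. The $u$- and $v$-factors are copies of a fixed nonzero $C_c^\infty$ function, rescaled to $\lambda$-cubes inside $T_1$ and $T_2$ respectively. If $p\ge1$, the $x$-factor is a similar function with integral zero on a $p$-dimensional $\lambda$-cube. If $p=0$, it equals $1$ and $-1$ at two fixed points.

There are $H\asymp\varpi\lambda^{-D}$ bumps $B_k$. For $\varepsilon\in\{\pm1\}^H$ let
$$f_\varepsilon=f_0+c_0\lambda^\gamma\sum_k\varepsilon_kB_k,\qquad\mu\equiv1 .$$
Since $\|f_\varepsilon-f_0\|_{C^\alpha}\to0$, these parameters lie in $\Theta$. Also $\|f_\varepsilon\|_{C^{\alpha+1}}\lesssim1/\lambda$.

Draw $\varepsilon$ uniformly, and then $(X^0,X,\hat U,U,\Phi)$ from the given coupling. Let $(\varepsilon',U',\Phi')$ be a conditionally independent copy of $(\varepsilon,U,\Phi)$ given $(X^0,X,\hat U)$. By Jensen's inequality, the event $\mathcal E=\{\Phi(U)=\hat U=\Phi'(U')\}$ has probability at least $P(\hat U=\Phi(U))^2$. It suffices to show that $P(\mathcal E)\to0$.

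Write $f=f_\varepsilon$, $f'=f_{\varepsilon'}$ and $\mathcal Z=(X^0,X,\varepsilon,\varepsilon')$. Given the data, $\hat U$ is independent of the parameter. Hence $\varepsilon'$ is independent of $(\varepsilon,U)$ given the data, and likewise with the roles exchanged. Given $\mathcal Z$, the vectors $U$ and $U'$ therefore have densities proportional to $e^{L_f}$ and $e^{L_{f'}}$. Draw $U^*$ from the first density, independently of everything else given $\mathcal Z$.

All bounds below hold with probability tending to one. Apply Lemma 3 to $(X,U^*)$ and all $2^H$ parameters. It gives
$$\max_i|U_i-U_i^*|\vee\max_i|U'_i-U_i^*|\le r:=C\sqrt{\log n/n}.$$
Note that $r+\varrho=o(\lambda)$.

*Step 2: the two parameters differ in at least $H/4$ signs.* The vector $\varepsilon'$ is a randomized function of the data. If the data came from $f_0$, it would be independent of $\varepsilon$, and the claim would fail with probability at most $e^{-H/8}$. Condition on the latent effects of both arrays, of which $O(n\varpi)$ lie in $T_2$. The likelihood ratio of $f_\varepsilon$ to $f_0$ has second moment at most $\exp(Cc_0^2n^2\varpi\lambda^{2\gamma})\le\exp(C'c_0^2H)$. For small $c_0$, the Cauchy–Schwarz inequality proves the claim.

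*Step 3: a noise vector that no smooth function cancels.* Put
$$G=\partial_1\log(f'/f),\qquad g_i=\sum_j\xi_{ij}[G(\cdot|U_i,U_j)],\qquad J=\{i:U_i^*\in T_1\}.$$
We claim that, for each fixed $C_1$,
$$\inf_{\|b\|_{C^\alpha}\le C_1}|(g+nb(U))_J|\gtrsim\sqrt n\,\sigma,\tag{C.1}$$
where $b$ ranges over maps from $\mathbb T$ to $\mathbb R^d$.

Condition on $\varepsilon$ and a regular $U$, and first regard $\varepsilon'$ as a fixed vector at Hamming distance at least $H/4$. In at least one eighth of the $u$-cubes, at least one eighth of the signs differ. Each such cube has an interior subcube of fixed relative size on which the derivative of the $u$-factor in $u_1$ has modulus $\gtrsim1/\lambda$. These subcubes contain $\gtrsim n$ of the $U_i$. The corresponding indices lie in $J$, because $r=o(\lambda)$.

For these indices, the $g_i$ involve only edges to $T_2$ and are therefore independent. We have $G=\partial_1(f'-f)/f'+O(\lambda^\gamma)$ and $\int Gf\,d\nu=O(\lambda^\gamma)$. So the first coordinate of $g_i$ has variance $\gtrsim\sigma^2$, while its summands are $O(\lambda^{\gamma-1})=o(\sigma)$. The Berry–Esseen theorem gives $\sup_zP(|g_i-z|\le c\sigma)\le1/4$.

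By Hoeffding's inequality, the bound in (C.1) for a fixed $b$ fails with probability at most $e^{-cn}$. Take a union bound over the $2^H$ values of $\varepsilon'$ and an $n^{-1}$-net for $b$. The net has log-cardinality $O(n^{d/\alpha})=o(n)$, so (C.1) follows. Lemma 2, with the same union over $\varepsilon'$, also gives $|g|\lesssim n^{1/2+\eta}\sqrt{\log n}$.

*Step 4: the difference of the scores.* Let $s=\nabla L_f(U)$ and $s'=\nabla L_{f'}(U')$. On $\mathcal E$ we have $U'=\chi(U)$ with $\chi=\Phi'^{-1}\circ\Phi\in\mathcal D(C)$, and $\|\chi-\mathrm{id}\|_\infty\lesssim r+\varrho$. Define
$$b(z)=\frac1n\sum_{j=1}^n\int\{f(x|z,U_j)-f'(x|\chi(z),U_j')\}\,\partial_1\log f'(x|\chi(z),U_j')\,d\nu .$$
The first factor is uniformly $O(\lambda)$ and is bounded in $C^\alpha$. The second is bounded and has $C^\alpha$ norm $O(1/\lambda)$. By (F1), $\|b\|_{C^\alpha}\le C_1$ for a constant $C_1$.

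Apply Lemma 2 to $\partial_1\log f'(x|u_i,u_j)-\partial_1\log f'(x|U_i,U_j)$ on $\max_i|u_i-U_i|\le2r$, for every value of $\varepsilon'$. This yields
$$|s'-s-g-nb(U)|\lesssim\sqrt n\log n.\tag{C.2}$$

We next show that $\|\nabla b\|_2\le n^{-1/2}$. On a ball of radius $h$, compare $\nabla b$ with its Taylor polynomial and use the equivalence of norms on polynomials. For $\varrho\le h\to0$, each point lies in $O(nh^d)$ of the balls centered at the $U_i$. Therefore
$$\frac1n\sum_i\sup_{|z-U_i|\le h}|\nabla b(z)|^2\lesssim\|\nabla b\|_2^2+h^{2\alpha-2}.\tag{C.3}$$
Since $b$ is bounded in the Sobolev space $H^{\alpha'}$, interpolation gives
$$\|\nabla b\|_2\lesssim\|b\|_2^{1-1/\alpha'},\qquad\|b\|_{H^\tau}\lesssim\|b\|_2^{1-\tau/\alpha'}.$$
Let $y=n^{-1/2}|b(U)|$. By (C.3), $\|b\|_2\lesssim y+\varrho\|\nabla b\|_2+\varrho^\alpha$. Hence $\|b\|_2\lesssim y+\varrho^{\alpha'}\lesssim y+1/n$.

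Given $U$, the scores of the edges are independent, centered and bounded. Thus $E|\sum_je^{2\pi\mathrm ik\cdot U_j}s_j|^2\lesssim n^2$ for every $k\in\mathbb Z^d$. Since $\tau>d/2$, Fourier expansion and Markov's inequality give
$$|\langle a(U),s\rangle|\le n\log n\,\|a\|_{H^\tau}\quad\text{simultaneously for all }a\in H^\tau.$$
The same holds for $(U',s')$.

Take the inner product in (C.2) with $b(U)=(b\circ\chi^{-1})(U')$. The function $b\circ\chi^{-1}$ is also bounded in $C^\alpha$, and its $L^2$ norm is comparable to that of $b$. If $y\ge1/n$, we obtain
$$n^2y^2\lesssim n\,y^{1-\tau/\alpha'}\log n+n^{1+\eta}y\log n .$$
In all cases, therefore, $\|b\|_2\lesssim(n^{-\alpha'/(\alpha'+\tau)}+n^{\eta-1})\log n$. Our choices of $\alpha',\tau,\eta$ now give $\|\nabla b\|_2=o(n^{-1/2})$. So $b$ belongs to the nonrandom compact convex set
$$\mathcal B=\{a:\|a\|_{C^\alpha}\le C_1,\ \|\nabla a\|_2\le n^{-1/2}\}.$$

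*Step 5: a contradiction.* By (C.3) with $h=r+\varrho$, every $a\in\mathcal B$ satisfies $n|a(U^*)-a(U)|\lesssim\sqrt{n\log n}$. Define
$$g_i^*=\sum_j\Big\{G(X_{ij}|U_i^*,U_j^*)-\int(Gf)(x|U_i^*,U_j^*)\,d\nu\Big\}.$$
For $i\in J$, only $O(n\varpi)$ terms are nonzero. Changing the centering density from $f(\cdot|U_i^*,U_j^*)$ to $f(\cdot|U_i,U_j)$ thus changes $g_i^*$ by $O(n\varpi\lambda^{\gamma-1}r)=o(\sigma)$. By Lemma 2, the remaining difference from $g$ has norm $O(\sqrt n\log n)$. Hence $|(g^*-g)_J|=o(\sqrt n\sigma)$.

Let $w$ be the point of smallest norm in the convex set $\{(g^*+na(U^*))_J:a\in\mathcal B\}$, extended by zero outside $J$. It is a function of $(\mathcal Z,U^*)$, and (C.1) gives $|w|\gtrsim\sqrt n\sigma$. Every element of the set has inner product at least $|w|^2$ with $w$. By (C.2), on $\mathcal E$,
$$\langle w,s'-s\rangle\ge|w|^2-o(\sqrt n\sigma)|w|\gtrsim\sqrt n\,\sigma|w|.\tag{C.4}$$
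On the other hand, integration by parts on $\mathbb T^n$ gives
$$E[\langle w,s\rangle^2\mid\mathcal Z,U^*]=-E[w^\top\nabla^2L_f(U)w\mid\mathcal Z,U^*]\lesssim n|w|^2,$$
and likewise for $s'$. Since $\sigma\to\infty$, Chebyshev's inequality shows that (C.4) with $w\neq0$ has vanishing probability. Thus $P(\mathcal E)\to0$. ∎

### C.3. Proof of Theorem 3

Set aside $\lfloor n/\log n\rfloor$ vertices for the pilot, and impute the others. Smooth with $\lambda$ equal to a large multiple of $\epsilon_n^{1/\alpha}$. Theorem 1(ii) and Lemma 7 give the upper bound.

For the lower bound, use the bumps of Section C.2 with $\varpi=1/4$ and $\lambda\asymp\epsilon_n^{1/\alpha}$. For small $c_0$, the functions $f_k=f_0+c_0\lambda^\alpha B_k$, paired with $\mu\equiv1$, lie in $\Theta$.

Suppose $k\ne l$ and $\|f_k\circ\Phi-f_l\|_\infty=\eta$. Every section $(f_k-f_l)(\cdot|u,\cdot)$ has $L^2$ norm $o(\lambda^\alpha)$. So (2.1) gives $\|\Phi-\mathrm{id}\|_2\lesssim\eta+o(\lambda^\alpha)$. Lemma 1(i) and the triangle inequality give the same bound for $\|\Phi-\mathrm{id}\|_\infty$. Hence $\|f_k-f_l\|_\infty\lesssim\eta+o(\lambda^\alpha)$, which forces $\mathrm{dist}(f_k,f_l)\gtrsim c_0\lambda^\alpha$.

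There are at least $n^c$ hypotheses, and $\mathrm{dist}$ is a pseudometric. Even with $U$ observed, their pairwise divergences are $O(c_0^2n^2\lambda^{2\alpha+D})=O(c_0^2\log n)$. Fano's inequality finishes the proof. ∎

### C.4. Proof of Theorem 4

By Theorem 1(ii), we may replace $\hat f_{ij}$ by $\psi(\cdot|U_i,U_j)$. Here $\psi=\hat f\circ\Phi$ is independent of $(X,U)$, and $\|\psi-f\|_\infty=o_P(n^{-1/2})$. Given $(X^0,U)$, the moment vectors are independent and bounded, with means uniformly $o_P(1/n)$. Their average covariance converges to $\Sigma$. Lindeberg's theorem and (F5), with $N=\binom n2$, give the result. ∎

### C.5. Proof of Theorem 5

Make the same replacement and condition on $X^0$. Let $\pi_{ij}$ and $m_{ij}$ be the true counterparts of $\hat\pi_{ij}$ and $\hat m_{ij}$. When the pilot is accurate,
$$E[A_{ij}|U]-m_{ij}=(\pi_{ij}/\hat\pi_{ij}-1)(m_{ij}-\hat m_{ij})=o(1/n).$$
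So $a=EA_{12}=\vartheta+O(h^2)+o(1/n)$.

Write the Hoeffding decomposition as $A_{ij}=a+l_i+l_j+w_{ij}+R_{ij}$, with $R_{ij}=A_{ij}-E[A_{ij}|U]$. The $l_i$ and $w_{ij}$ are bounded, $|R_{ij}|\lesssim1/h$, and $\mathrm{Var}(R_{ij}|U)\asymp1/h$. Put $v=\mathrm{Var}(R_{12})$ and $s^2=4\mathrm{Var}(l_1)+2v/n\gtrsim1/(nh)$. Then
$$\sqrt n(\hat\vartheta-\vartheta)=\frac2{\sqrt n}\sum_il_i+\sqrt n\binom n2^{-1}\sum_{i<j}R_{ij}+o_P(s).$$
With the $l_i$ listed first, the summands are martingale differences that are uniformly $o(s)$. Their conditional variances sum to $s^2(1+o_P(1))$. The martingale central limit theorem gives $\sqrt n(\hat\vartheta-\vartheta)/s\overset d\to N(0,1)$.

Next,
$$V_i-\hat\vartheta=\frac2{n-2}\sum_j(A_{ij}-\hat\vartheta)=2l_i+\frac2{n-2}\sum_jR_{ij}+e_i,\qquad Ee_i^2=O(1/n)=o(s^2).$$
The variances of
$$n^{-1}\sum_il_i^2,\qquad n^{-2}\sum_{i\neq j}l_iR_{ij},\qquad n^{-3}\sum_i\Big(\sum_jR_{ij}\Big)^2$$
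are $O(s^2/n)$, $O(s^4/n)$ and $O(s^4/n)$ respectively, and all are $o(s^4)$. Hence $\Gamma^2=4\mathrm{Var}(l_1)+4v/n+o_P(s^2)$. The sample variance of the $A_{ij}$ is $v(1+o_P(1))$, so $\Gamma_m^2/s^2\to1$ in probability.

Finally, Bernstein's inequality gives $\max_i|V_i-\vartheta|=O_P(1)=o_P(\sqrt ns)$. Applying (F5) to $(V_i-\vartheta)/s$ yields
$$(\Gamma^2/\Gamma_m^2)\,\ell\{V_i-\vartheta\}=n(\hat\vartheta-\vartheta)^2/s^2+o_P(1)\overset d\to\chi_1^2.\qquad∎$$
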